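# Multiplicity one for (Sp₂ₘ₊₂ₙ, Sp₂ₘ × Sp₂ₙ) and (SO₂ₙ, GLₙ), and a counterexample to the Aizenbud–Gourevitch conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two symmetric pairs of the title are Gelfand pairs over every local field of characteristic zero. We also show that the Aizenbud–Gourevitch conjecture, that all symmetric pairs are regular, is false over every $p$-adic field.

## 1. Introduction

Let $F$ be a local field of characteristic zero. We identify algebraic groups with their $F$-points. Over archimedean fields, distributions are tempered and representations are Casselman–Wallach.

Let $\theta$ be an involution of a reductive group $G$. Put $H=G^\theta$, $\sigma(g)=\theta(g^{-1})$ and $\mathfrak p=\mathfrak g^{-\theta}$. Following [AG1], the pair $(G,H)$ is called

- *Gelfand* if $\dim\operatorname{Hom}_H(\pi,\mathbb C)\le1$ for every irreducible admissible $\pi$;
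- *GK* if $\sigma$ fixes every $H$-bi-invariant distribution on $G$;
- *good* if $\sigma$ preserves every closed double coset of $H$.

An element $g\in G$ is *admissible* if conjugation by $g$ commutes with $\theta$, if $g^2$ acts on $\mathfrak p$ as an element of $H$, and if $g$ preserves every closed $H$-orbit in $\mathfrak p$. The pair is *regular* if each admissible $g$ that fixes all $H$-invariant distributions on the non-nilpotent part of $\mathfrak p/\mathfrak p^H$ also fixes all $H$-invariant distributions on $\mathfrak p/\mathfrak p^H$.

Aizenbud and Gourevitch conjectured that every symmetric pair is regular, and hence that every good pair is GK [AG1, §7.5].

**Previous results.** Regularity over all local fields is known for several classical families [AG1, AG2] and for the "nice" pairs (Sayag; Aizenbud [A]). Over $\mathbb C$, after reductions by Rubio [R], the conjecture was proved in 2026 by Li–Xiao–Yu [LXY] and, for connected groups, by Ge [Ge]. The pairs of the title (types CII and DIII) are two of the four families that required new arguments in those papers. Those arguments use Gaussians and do not apply to $p$-adic fields. To my knowledge, the Gelfand property of both families was open over $\mathbb R$ and over $p$-adic fields, apart from small rank, and no counterexample to the conjecture was known.

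**Theorem A.** *The pairs $(\mathrm{Sp}_{2m+2n},\mathrm{Sp}_{2m}\times\mathrm{Sp}_{2n})$ and $(\mathrm{SO}_{n,n},\mathrm{GL}_n)$ are regular, GK and Gelfand over every local field of characteristic zero.*

The new cases are $F\neq\mathbb C$, which we assume from now on.

**Theorem B.** *Let $E/F$ be any quadratic extension of $p$-adic fields, and let $G$ be the non-split form of $\mathrm{Spin}_5=\mathrm{Sp}_4$ over $F$. There is a symmetric pair $(G,\mathrm{SL}_2(E))$ that is good, but is not regular, not GK, and not Gelfand.*

The pair in Theorem B is an $F$-form of $(\mathrm{Sp}_4,\mathrm{Sp}_2\times\mathrm{Sp}_2)$, so regularity depends on the rational form. We do not decide the conjecture for general real pairs.

**Method.** Vilonen and Xue [VX] study sheaves on the nilpotent cone of $\mathfrak p$ by induction from $\theta$-stable parabolic subgroups, using the fact that this induction commutes with Fourier transform. For our two families, they show that it produces all character sheaves with nilpotent support.

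We transfer this idea to $p$-adic distributions. The obstacle to regularity is that exchanging the two blocks does not preserve all nilpotent orbits. We show that a distribution negated by this exchange yields a parabolically induced distribution of the same kind on a smaller pair (§4). Commutation with Fourier transforms then shows that the relevant induction is injective (§3).

The use of auxiliary vectors is inspired by [AGRS], and the removal of a longest Jordan block by [KP]. For $F=\mathbb R$ we adapt the Gaussian method of [LXY, Ge].

## 2. Notation and two tools

Let $V=V_+\oplus V_-$ carry a nondegenerate form $\langle\,,\rangle$ of one of two types:

- **C:** the form is symplectic and $V_+\perp V_-$;
- **D:** the form is symmetric and $V_\pm$ are isotropic.

Let $\vartheta$ act by $\pm1$ on $V_\pm$. Put $G=\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$, and $\theta=\operatorname{Ad}\vartheta$. Then $H$ is the group of isometries preserving $V_\pm$, and $\mathfrak p$ consists of the skew-adjoint operators $x$ with $xV_\pm\subset V_\mp$. For $a,v\in V$, define the skew-adjoint operator
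$$(a\cdot v)z=\langle a,z\rangle v-\langle z,v\rangle a .$$

Through §5 we assume $\dim V_+=\dim V_-$. A *swap* is an isometry exchanging $V_+$ and $V_-$. A distribution on $\mathfrak p$ is *skew* if it is $H$-invariant and negated by swaps. When $V=0$ the identity counts as a swap.

Through §4 the field $F$ is $p$-adic, with uniformizer $\varpi$ and $|\varpi|=q^{-1}$. Norms take their nonzero values in $q^{\mathbb Z}$.

**Restriction to a fibre** (Frobenius descent, [B, §1.5]). Let $Y\to Y_0$ be an equivariant map to a homogeneous space. A distribution on $Y$ that is equivariant under a character is, locally on $Y_0$, the product of a smooth measure and a distribution on the fibre. We call the latter its *restriction*.

The support of the restriction is the intersection of the original support with the fibre. It is equivariant under the stabilizer, with the character corrected by the ratio of the modular characters. Restriction can be done in stages.

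**Pushforward.** Let $F^\times$ act on an $l$-space $Z$. Let $a:Z\to A\setminus0$ be an equivariant map, where $A$ is a vector space. Let $p:Z\to P$ be an invariant map that is proper on $\{\|a\|=1\}$.

An $F^\times$-invariant distribution $\eta$ on $Z$ is the same as a distribution on $Z/F^\times$. Its pushforward along the proper map $Z/F^\times\to P$ is
$$p_*\eta(\varphi)=\eta\big((\varphi\circ p)\,1_{\|a\|=1}\big),$$
which is therefore independent of the norm. A proper injective map is a closed embedding, so we have:

**(P)** If $p_*\eta=0$, and each nonempty fibre of $p$ over an open set $O\subset P$ is a single $F^\times$-orbit, then $\eta=0$ on $p^{-1}(O)$.

## 3. Injectivity of a parabolic induction

The first lemma is an elementary substitute for known irreducibility results on coinvariants of the Weil representation (Kudla–Rallis, Yamana).

**Lemma 1.** *Let $B$ be a symplectic space of dimension $2r$, and let $k>2r$. Let $\mathcal K\ne0$ be a space of $\mathrm{Sp}(B)$-invariant distributions on $B^k$. Suppose $\mathcal K$ is stable under $\mathrm{GL}_k(F)$ and under the symplectic Fourier transform in each variable. Then the support of some member of $\mathcal K$ contains a tuple spanning $B$.*

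*Proof.* We use induction on $r$. The case $r=0$ is trivial.

Suppose first that some support contains a tuple $X$ whose entries are not pairwise orthogonal. We may assume $\langle X_1,X_2\rangle\neq0$. On the open set defined by this inequality, restrict the members of $\mathcal K$ to a fibre of
$$X\mapsto (X_1,\ X_2/\langle X_1,X_2\rangle).$$
Write $B=B_0\perp B'$ with $B_0=FX_1+FX_2$. The fibre is $F^\times\times B_0^{k-2}\times B'^{\,k-2}$.

Pair the restrictions with all test functions on the first two factors. The results span a nonzero space satisfying the hypotheses for $(B',k-2)$, because Fourier transforms and linear changes of variables factor over $B_0\perp B'$. By induction, some support contains a tuple spanning $B'$. Together with $X_1,X_2$, this gives a tuple spanning $B$.

Otherwise, all supports consist of isotropic tuples. Fix a nontrivial additive character $\psi$. Each $\lambda\in\mathcal K$ and its partial Fourier transforms are fixed by multiplication by $\psi(t\langle X_i,X_j\rangle)$. Hence $\lambda$ is invariant under $X_j\mapsto X_j+tX_i$ for $i\neq j$, and so under $\mathrm{SL}_k$.

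Let $j\le r$ be the largest rank of a tuple in $\operatorname{supp}\lambda$, and suppose $j>0$. On the rank $j$ stratum, restrict $\lambda$ to the tuples spanning a given isotropic subspace $L$. These form one $\mathrm{SL}_k$-orbit, so the restriction is a nonzero multiple of Haar measure on $L^k$. The group $\mathrm{GL}(L)$ scales this measure by $|\det|^k$. The modular character of the stabilizer of $L$ is $|\det|^{2r-j+1}$. Since $k>2r\ge 2r-j+1>0$, this is impossible.

Thus $\mathcal K=\mathbb C\delta_0$. This space is not stable under Fourier transform when $r>0$, a contradiction. ∎

Put $A=V_+$ in type C and $A=V_-$ in type D. Let
$$Z=\{(x,a)\in\mathfrak p\times(A\setminus0):xa=0\},\qquad p(x,a)=x.$$
For fixed $a$, the space $\{x:xa=0\}$ is the $\mathfrak p$-part of the $\theta$-stable parabolic subalgebra stabilizing $Fa$. The $\mathfrak p$-part of its nilradical is $a\cdot V_-$. So $p_*$ below is the analogue for distributions of the induction functor of [VX].

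**Lemma 2.** *Let $\eta$ be a distribution on $Z$ invariant under $H$, under scaling of $a$, and under the translations $(x,a)\mapsto(x+a\cdot v,a)$ for $v\in V_-$. If $p_*\eta=0$, then $\eta=0$.*

*Proof. Type C.* Let $k=\dim V_\pm$. A basis $(v_i)$ of $V_-$ identifies $A^k$ with $\mathfrak p$ by $X\mapsto\sum X_i\cdot v_i$. Then $Z=\{(X,a):X_i\in a^\perp\}$, and the translations are $X_i\mapsto X_i+t_ia$.

Consider all distributions on $Z$ that have zero pushforward and are invariant under $\mathrm{Sp}(A)$, scaling and translations. This space is stable under $\mathrm{GL}_k$. It is also stable under Fourier transform in each $X_i$. Indeed, that transform commutes with $p_*$, and it exchanges support in $a^\perp$ with invariance under $Fa$.

Restrict these distributions to the fibre over a fixed $a$, and divide by the translations. We obtain a space $\mathcal K$ as in Lemma 1, with $B=a^\perp/Fa$ of dimension $k-2$.

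If $\mathcal K\neq0$, some support contains a tuple spanning $B$. Since $k>\dim B$, this tuple has a lift $X$ spanning $a^\perp$. Then $(X,a)$ lies in the support of one of our distributions on $Z$. But on the open set of tuples of rank at least $k-1$, the line $Fa$ is determined by $X$. This contradicts (P).

*Type D.* Write $x=(\alpha,\beta)$, where $\alpha$ is an alternating form on $A$ and $\beta\in\Lambda^2A$. The equation $xa=0$ says that $a\in\operatorname{rad}\alpha$. The translations move $\beta$ by $a\wedge A$.

The Fourier transform $\hat\eta$ in $\beta$ is therefore supported on triples $(\alpha,\alpha',a)$, with $\alpha,\alpha'$ alternating forms, such that
$$a\in R:=\operatorname{rad}\alpha\cap\operatorname{rad}\alpha'.$$
It is invariant under $\mathrm{SL}(A)\times F^\times$ and has zero pushforward.

Suppose $\hat\eta\ne0$, and let $j$ be the minimum of $\dim R$ on its support. The set $\dim R\le j$ is open, so (P) gives $j\geq2$. On the stratum $\dim R=j$, restrict $\hat\eta$ to the fibre over a flag $Fa\subset R$.

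Choose a basis of $A$ adapted to this flag. The element
$$\big(\operatorname{diag}(t,t^{-1},1,\dots,1),\ t^{-1}\big)\in \mathrm{SL}(A)\times F^\times$$
acts trivially on the fibre. The modular character of the stabilizer takes the value $|t|^{\pm j}$ on it. So the restriction is zero, a contradiction. ∎

## 4. The $p$-adic case

**Proposition 3.** *A skew distribution supported on the nilpotent cone of $\mathfrak p$ is zero.*

*Proof.* We use induction on $\dim V$. Suppose $\xi\ne0$ is such a distribution, and let $d$ be minimal with $x^d=0$ on $\operatorname{supp}\xi$. Since $\delta_0$ is not skew, $d\ge2$.

Choose $\ell\in\{d-1,d\}$ to be even in type C and odd in type D. For $x\in\mathfrak p$, $u\in V_+$, $w\in V_-$ and $i\geq0$, we have
$$\langle x^iu,u\rangle=\langle x^iw,w\rangle=0,\qquad \langle x^iu,w\rangle=\langle x^iw,u\rangle,$$
and the last pairing vanishes when $i\equiv\ell \pmod 2$.

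**Step 1: removing two Jordan chains.** Let $Y$ be the set of $(x,u,w)\in\mathfrak p\times V_+\times V_-$ such that
$$x^{\ell+1}=0,\qquad \langle x^iu,w\rangle=\delta_{i,\ell-1}\quad(i\geq0).$$
Only the equations with $i=\ell-1,\ell-3,\dots$ are not automatic. When $x^{\ell-1}u\neq0$, they are independent linear equations in $w$.

Dividing $du\,dw$ by the differentials of these equations gives measures on the fibres of $Y\to\mathfrak p$. Integrating along the fibres and applying $\xi$ defines a distribution $\tilde\xi$ on $Y$. Its support is the preimage of $\operatorname{supp}\xi$.

The distribution $\tilde\xi$ is $H$-invariant. It is invariant under $(u,w)\mapsto(tu,t^{-1}w)$, because $\dim V_+=\dim V_-$. For a swap $s$, it is negated by $(x,u,w)\mapsto(sxs^{-1},sw,su)$.

A point of $Y$ determines a *frame* $u_i=x^iu$, $w_i=x^iw$, for $0\le i<\ell$. These vectors have prescribed parities and satisfy
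$$\langle u_i,u_j\rangle=\langle w_i,w_j\rangle=0,\qquad\langle u_i,w_j\rangle=(-1)^j\delta_{i+j,\ell-1}.$$
The group $H$ is transitive on such frames. Fix one, and let $V'$ be its orthogonal complement. This is a smaller space of the same type, with $\dim V'_+=\dim V'_-$. Write $H'$ and $\mathfrak p'$ for the associated objects. Let $S$ be the fibre of $Y$ over the frame, and let $\eta$ be the restriction of $\tilde\xi$ to $S$.

For $x\in S$, put $a=x^\ell u_0$ and $b=x^\ell w_0$. Both lie in $V'$ and are killed by $x$. Let $x'\in\mathfrak p'$ be the compression of $x$ to $V'$. Pairing with the frame gives
$$xz=x'z-\langle a,z\rangle w_0-\langle b,z\rangle u_0\qquad(z\in V').\tag{1}$$
Thus $x\mapsto(x',a,b)$ is a closed embedding of $S$, and $x'a=x'b=0$. Iterating (1) and using $x^{\ell+1}=0$ gives
$$x'^{\,\ell+1}z=\langle a,z\rangle b+\langle b,z\rangle a.\tag{2}$$
Hence $x'$ is nilpotent. Since $a$ and $b$ have opposite parities, (2) also shows that $x'$ determines $a\otimes b$.

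All the groups involved in this restriction are unimodular. So $\eta$ is invariant under $H'$ and under $(a,b)\mapsto(ta,t^{-1}b)$. Extend a swap $s'$ of $V'$ by $u_i\leftrightarrow w_i$. This shows that $\eta$ is negated by
$$(x',a,b)\mapsto(s'x's'^{-1},\,s'b,\,s'a).\tag{3}$$

Suppose $d=\ell$. Then $a=b=0$ on $\operatorname{supp}\eta$, so $\eta$ is a skew distribution on the nilpotent cone of $\mathfrak p'$. It vanishes by induction. However, $\operatorname{supp}\xi$ contains some $x$ with $x^{\ell-1}\neq0$. The pairing $\langle x^{\ell-1}u,w\rangle$ is then not identically zero, so $x$ lifts to $Y$. This is a contradiction. From now on $d=\ell+1$.

**Step 2: two pushforwards.** Let $\eta_a$ and $\eta_b$ be the pushforwards to $\mathfrak p'$ of $\eta|_{a\ne0}$ and $\eta|_{b\neq0}$. The required properness follows from (2). Both are $H'$-invariant and have nilpotent support. We claim that $\eta_a=\eta_b$.

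Let $\varphi$ be a test function on $\mathfrak p'$. By (2), there is $C\in q^{\mathbb Z}$ with $\|a\|\,\|b\|\le C$ on the part of $S$ over $\operatorname{supp}\varphi$. On that part,
$$\chi(a,b)=1_{\|a\|\le1}-1_{\|b\|>C}$$
is the indicator function of $\{\|a\|\le1,\ \|b\|\le C\}$. So $\varphi\chi$ is a test function on $S$. Moreover,
$$\chi(a,b)-\chi(\varpi^{-1}a,\varpi b)=1_{\|a\|=1}-1_{\|b\|=qC}.$$
Invariance of $\eta$ under $F^\times$ now gives $\eta_a(\varphi)=\eta_b(\varphi)$, proving the claim.

By (3), $s'\eta_a=-\eta_b=-\eta_a$. Thus $\eta_a$ is skew, and $\eta_a=0$ by induction.

**Step 3: a support condition.** Over the open set $x'^{\,\ell+1}\ne0$, equation (2) determines $(a,b)$ up to $F^\times$. By (P), $\eta$ vanishes where $a$ and $b$ are both nonzero.

It follows that no $x\in\operatorname{supp}\xi$ has both $x^\ell V_+\ne0$ and $x^\ell V_-\neq0$. Otherwise, choose $u,w$ so that $x^\ell u$, $x^\ell w$ and $\langle x^{\ell-1}u,w\rangle$ are all nonzero. Solving a triangular system gives a polynomial $f$ with $f(0)\neq0$ and $(x,u,f(x^2)w)\in Y$. This is a point of $\operatorname{supp}\tilde\xi$ with $a,b\neq0$, which is impossible.

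So $\eta|_{a\neq0}$ is a distribution on
$$S_0=\{x\in S: a\neq0,\ x^\ell V_-=0\}.$$
On $S_0$ we have $b=0$. Thus $S_0$ is a closed subset of the space $Z$ of Lemma 2 for $V'$.

**Step 4: this distribution is induced.** Let $U$ be the span of the $u_i$, and identify $V'$ with $U^\perp/U$. Restrict $\tilde\xi$ to the fibre over the half-frame $(u_i)$, and then to the open set $x^\ell u_0\ne0$. By Step 3, the result is a distribution $\zeta$ on
$$T=\{(x,w):(x,u_0,w)\in Y,\ \ x^iu_0=u_i\ (i<\ell),\ \ x^\ell u_0\ne0,\ \ x^\ell V_-=0\}.$$
For fixed $x$, the vector $w$ ranges over a coset of $V_-\cap U^\perp$. The definition of $\tilde\xi$ uses Haar measure on this coset. Hence $\zeta$ is invariant under $w\mapsto w+v$ for $v\in V'_-$.

Let $N\subset H$ be the unipotent group acting trivially on $U$ and on $U^\perp/U$. It acts simply transitively on the completions $(w_i)$ of the half-frame. Therefore $T=N\times S_0$, and $\zeta=dn\otimes\eta|_{a\ne0}$ for a Haar measure $dn$.

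The $S_0$-coordinate of $(x,w)$ is $(x',a)$, where $a$ is represented by $x^\ell u_0$ and

$$x' \text{ is the operator induced on } U^\perp/U \text{ by } x+a\cdot w.$$

This follows from (1) on $\{1\}\times S_0$, and both sides are $N$-invariant. Consequently, translation by $v$ has the form
$$(n,y)\mapsto(\kappa(v,n,y),\ \Phi_vy),\qquad \Phi_v(x',a)=(x'+a\cdot v,\ a).$$

Fix $y$ and use exponential coordinates on $N$. The map $n\mapsto\kappa(v,n,y)$ is polynomial in $(v,n)$. So is its inverse, which comes from translation by $-v$. Its Jacobian is therefore a unit of the polynomial ring, hence equal to its value $1$ at $v=0$.

Thus these maps preserve $dn$, and $\eta|_{a\neq0}$ is invariant under every $\Phi_v$. Since $\eta_a=0$, Lemma 2 gives $\eta|_{a\neq0}=0$.

Finally, $\operatorname{supp}\xi$ is stable under swaps and $d=\ell+1$. So there are $x\in\operatorname{supp}\xi$ and $u\in V_+$ with $x^\ell u\neq0$. They extend to a point of $\operatorname{supp}\tilde\xi$ with $a\neq0$. This is a contradiction. ∎

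## 5. The real case

**Proposition 4.** *If $F=\mathbb R$, every skew distribution $\xi$ on $\mathfrak p$ is zero.*

*Proof.* Choose an isometry $J$ such that $\langle v,Jw\rangle$ is an inner product and

- $J^2=-1$ and $J\vartheta=\vartheta J$ in type C;
- $J^2=1$ and $J\vartheta=-\vartheta J$ in type D.

Choose a swap $s$ commuting with $J$. The centralizer $K$ of $J$ in $H$ is $\mathrm U(n)\times \mathrm U(n)$ or $\mathrm O(n)$.

Write an element of $\mathfrak p$ as $x+y$, where $x$ commutes with $J$ and $y$ anticommutes with it. Then $\gamma=\exp(\operatorname{tr}x^2-\operatorname{tr}y^2)$ is a Gaussian fixed by $K$ and $s$. Let $\mathcal I$ be the ideal of polynomials on $\mathfrak p$ generated by the entries of $[x,y]$.

*Claim: every $K$-invariant polynomial negated by $s$ lies in $\mathcal I$.*

By the first fundamental theorems for $\mathrm{GL}_n$ and $\mathrm O_n$, the $K$-invariants are generated by traces of words in $x,y,J,\vartheta$. The swap negates such a trace if $\vartheta$ occurs an odd number of times, and fixes it otherwise. Modulo $\mathcal I$, the traces of the first kind are, up to sign,
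$$\operatorname{tr}(\vartheta x^iy^j)\quad\text{and}\quad\operatorname{tr}(\vartheta Jx^iy^j).$$
We have $\operatorname{tr}\vartheta=0$. Also, $\vartheta$ anticommutes with $x$ and $y$, and $\vartheta J$ anticommutes with $x$. By cyclicity of the trace, all of these vanish modulo $\mathcal I$, except possibly $\operatorname{tr}(\vartheta Jy^j)$.

If $j$ is odd in type C or even in type D, then $\vartheta Jy^j$ maps $V_\pm$ to $V_\mp$. In the remaining cases it is skew-adjoint. Either way its trace is zero, which proves the claim.

Now let $M\in\mathfrak h$ anticommute with $J$. The derivative of $\gamma$ along $M$ is $-4\operatorname{tr}(M[x,y])\,\gamma$, and the quadrics $\operatorname{tr}(M[x,y])$ generate $\mathcal I$. For every polynomial $P$, invariance of $\xi$ gives
$$\xi\big(\operatorname{tr}(M[x,y])\,P\gamma\big)=\xi(P_1\gamma),\qquad \deg P_1\le\deg P.$$

We deduce that $\xi(P\gamma)=0$ for homogeneous $P$, by induction on the degree. After averaging, we may assume that $P$ is $K$-invariant and negated by $s$. Then $P\in\mathcal I$, and the displayed identity lowers its degree.

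Polynomial multiples of $\gamma$ are dense in the Schwartz space, so $\xi=0$. ∎

## 6. Proof of Theorem A

A *descendant* of $(G,H)$ is a pair of centralizers $(G_c,H_c)$, where $c=g\sigma(g)$ is semisimple. We use the following results of [AG1].

1. Products of regular pairs are regular. A good pair whose descendants are all regular is GK (7.4.4, 7.4.5).
2. If $G$ is connected and $H^1(F,H_c)$ is trivial for all descendants, the pair is good (§7.1).
3. A GK pair is Gelfand if $G$ has an anti-involution preserving $H$ and every closed conjugacy class (8.1.5, 8.2.3).

We now allow $\dim V_+\neq\dim V_-$ in type C.

**Regularity.** An admissible $g$ normalizes $H$, so it lies in $H$ or is a swap. Suppose it is a swap, and let $\xi$ be $H$-invariant. Then $\xi-g\xi$ is skew. The hypothesis in the definition of regularity puts its support in the nilpotent cone, so it vanishes by Proposition 3 or 4. The same argument applies with $\mathrm O(V)$ in place of $\mathrm{SO}(V)$.

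**Descendants.** The operator $c+c^{-1}$ is self-adjoint and commutes with $\vartheta$. Decompose $V$ into its primary components. The eigenspaces $c=\pm1$ give pairs of the original type, with full orthogonal groups in type D.

On any other component $V_0$, the operator $c+c^{-1}$ generates a field $L$. The operator $\delta=c-c^{-1}$ is invertible and skew-adjoint, exchanges $V_{0,\pm}$, and satisfies $\delta^2\in L$. Hence $V_0=L[\delta]\otimes_LV_{0,+}$.

The space $V_{0,+}$ is symplectic over $L$. Its form lifts $\langle v,w\rangle$ in type C and $\langle\delta v,w\rangle$ in type D. The centralizer of $c$ on $V_0$ is the unitary group of the sesquilinear extension of this form. The resulting pair over $L$ is $(\mathrm U_{2r},\mathrm{Sp}_{2r})$, or $(\mathrm{GL}_{2r},\mathrm{Sp}_{2r})$ if $L[\delta]$ is split.

These pairs are regular. Their space $\mathfrak p$ is the space of self-adjoint operators, and an admissible element acts on it through a symplectic similitude.

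- Suppose $L$ is $p$-adic. Self-adjoint operators on a symplectic space that are conjugate under $\mathrm{GL}$ are conjugate under $\mathrm{Sp}$, by the classification of pairs of alternating forms. So the similitude preserves every orbit. It therefore fixes all invariant distributions [BZ, 6.13–6.15].
- If $L=\mathbb C$, or if the pair is the real unitary one, the similitude factor is a square. So the element acts as an element of $\mathrm{Sp}_{2r}$.
- The pair $(\mathrm{GL}_{2r}(\mathbb R),\mathrm{Sp}_{2r}(\mathbb R))$ is regular by [AS, Theorem C].

Thus each descendant is a product of regular pairs or, in type D, the determinant-one part of such a product. Passing to that part changes neither $H_c$ nor $\mathfrak p$, and adds no admissible elements. So all descendants are regular.

Each $H_c$ is a product of general linear groups and restrictions of scalars of symplectic groups. Hence $H^1(F,H_c)=1$. By (1) and (2), the pair is good and GK.

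**The Gelfand property.** Put $\tau(g)=\iota g^{-1}\iota$, as in [MVW, Ch. 4]. In type C, take $\iota$ to be an involution preserving $V_\pm$ and negating the form. In type D, take $\iota$ to be an involutive swap, so that $\det\iota=(-1)^n$. In both cases $\tau(H)=H$.

Let $g\in G$ be semisimple. Away from the eigenvalues $\pm1$, the space $V$ is a Hermitian or skew-Hermitian module over $F[g]$. Conjugating coordinates in an orthogonal basis gives an involution that inverts $g$ and has eigenspaces of equal dimension. It negates the form in type C and preserves it in type D.

Such an involution also exists on each eigenspace $g=\pm1$, as these have even dimension. The resulting involution of $V$ lies in $G\iota$. So $\tau(g)$ is $G$-conjugate to $g$, and (3) completes the proof. ∎

## 7. Proof of Theorem B

Let $\omega$ be the quadratic character of $F^\times$ attached to $E/F$. In this section, $V$ is the space of Hermitian $2\times2$ matrices, with
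$$Q=\det,\qquad B(v,v')=Q(v+v')-Q(v)-Q(v').$$
Choose $\alpha\in F^\times$ with $\omega(\alpha)=-1$. Put $W=V\perp Fe$, where $Q(e)=\alpha$. The form $-\mathrm N_{E/F}\perp\langle\alpha\rangle$ is anisotropic, so $W$ has Witt index one.

Let $G=\mathrm{Spin}(W)$, and let $\theta$ be conjugation by $e$ in the Clifford algebra. Then $H=\mathrm{Spin}(V)=\mathrm{SL}_2(E)$. It acts on $\mathfrak p=Ve\cong V$ by $v\mapsto hvh^*$.

**Orbits.** For $c\ne0$, the set $\{Q=c\}$ is a single $H$-orbit. Indeed, $p$-adic Hermitian forms are classified by rank and determinant, and every element of norm one is the determinant of a unitary matrix.

The nonzero null vectors are $v=czz^*$, with $c\in F^\times$ and $z\in E^2\setminus0$. They form two non-closed orbits, distinguished by $\operatorname{sgn}v=\omega(c)$. Since
$$B(czz^*,c'z'z'^*)=cc'\,\mathrm N_{E/F}\det(z,z'),$$
we have $\omega(B(v,v'))=\operatorname{sgn}v\operatorname{sgn}v'$ for non-orthogonal null vectors $v,v'$.

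**The pair is not regular.** Choose $v_0\in V$ with $Q(v_0)=\alpha$, and let $r$ be the reflection in $v_0$. Put $g=\alpha^{-1}v_0e\in G$. Then
$$g^2=-1,\qquad\theta(g)=-g,\qquad\sigma(g)=g.$$
On $W$, the element $g$ negates $e$ and acts by $r$ on $V$. So it acts on $\mathfrak p$ by $-r$.

It preserves the origin and every orbit in $\{Q\neq0\}$. Hence it is admissible, and by [BZ, 6.13–6.15] it fixes all invariant distributions on $\{Q\ne0\}$.

For null $v$ we have $B(v,-rv)=B(v,v_0)^2/\alpha$. Therefore
$$\operatorname{sgn}(-rv)=-\operatorname{sgn}v,\tag{4}$$
first when $B(v,v_0)\ne0$, and then for all nonzero null $v$ by continuity.

The $\mathrm O(V)$-invariant measure $|dv/dQ|$ on the null cone is homogeneous of degree $2$, so it is finite near the origin. Thus
$$\xi=\operatorname{sgn}\cdot\,|dv/dQ|$$
is a nonzero $H$-invariant distribution on $\mathfrak p$. By (4), $g\xi=-\xi$. So the pair is not regular.

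**The pair is good.** For $k\in G$, write $k\cdot e=te+v$ with $v\in V$. The double coset $HkH$ is closed exactly when $v=0$ or $Q(v)\neq0$. Since $Q(v)=\alpha(1-t^2)$, a closed double coset is determined by $t$. Both $\theta$ and inversion preserve $t=B(k\cdot e,e)/2\alpha$. Hence $\sigma$ preserves every closed double coset.

**The pair is not GK.** For null $v\in V$, we have $g\exp(ve)\cdot e=-e+2\alpha\,rv$. So $G/H=G\cdot e$ contains the translate by $-e$ of the null cone of $V$. Place $\xi$ on this translate and lift it to an $H$-bi-invariant signed measure on $G$.

The sign of this measure on $Hg\exp(ve)H$ is a constant times $\operatorname{sgn}v$. On the other hand,
$$\sigma(g\exp(ve))=\exp(ve)\,g=g\exp\big((-rv)e\big).$$
By (4), $\sigma$ exchanges the double cosets on which the measure is positive and negative. So it does not fix the measure.

**The pair is not Gelfand.** Let $I$ be the space of locally constant functions on the nonzero null vectors of $W$ satisfying
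$$f(tn)=\omega(t)|t|^{-2}f(n).$$
Let $P$ be the stabilizer of a null line $Fn_0\subset V$. Then $I$ is induced from a character of $P$, so it has finite length.

On the null cone of a $d$-dimensional quadratic space, functions homogeneous of type $|t|^{2-d}$ have an invariant integral over the projective quadric. We use this to define two $H$-invariant functionals on $I$.

- Let $\lambda_1(f)$ be the integral of $f\cdot\operatorname{sgn}$ over the quadric of $V$.
- Embed $f$ in a holomorphic family $f_s$, homogeneous of type $\omega(t)|t|^{-3-s}$, with $f_{-1}=f$. Let $\lambda_2(f)$ be the value at $s=-1$ of the meromorphic continuation of
$$\int f_s(n)\,\omega(B(n,e))\,|B(n,e)|^s,$$
taken over the quadric of $W$.

The divisor $B(n,e)=0$ is smooth, so the last integral is locally a Tate integral $\int\phi(y)\omega(y)|y|^s\,dy$. It has no pole at $s=-1$, because $\omega\neq1$.

The functional $\lambda_1$ is nonzero and supported on this divisor, while $\lambda_2$ is nonzero away from it. Hence $\dim\operatorname{Hom}_H(I,\mathbb C)\ge2$. It remains to show that only one composition factor of $I$ can carry invariant functionals.

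The unipotent radical of $P$ is $N\cong n_0^\perp/Fn_0$, and $N/(N\cap H)\cong F$. An element of $P$ with $n_0\mapsto cn_0$ and $e\mapsto\pm e$ acts on this quotient by $\pm c$.

A torus of $H$ supplies elements $h_z$ with $c=\mathrm N_{E/F}z$, for all $z\in E^\times$. Since $H$ is transitive on the null lines of $V$, the coset $Hg$ meets $P$. An element of the intersection negates $e$, and has $\omega(-c)=-1$ by (4). Thus all nontrivial characters $\psi$ of $N/(N\cap H)$ are conjugate under $P$.

The Bruhat decomposition gives an exact sequence of $N$-modules
$$0\to C_c^\infty(N)\to I\to\mathbb C\to0,$$
so $\dim I_{N,\psi}=1$. Twisted Jacquet functors are exact. Hence exactly one composition factor $\pi$, counted with multiplicity, has $\pi_{N,\psi}\neq0$. It is the same factor for all these $\psi$.

Let $\rho$ be any other composition factor. Then $N$ acts trivially on $\rho_{N\cap H}$, so every $H$-invariant functional on $\rho$ factors through $\rho_N$. But the eigenvalues of $h_z\in H$ on the unnormalized Jacquet module $I_N$ are $|\mathrm N_{E/F}z|^2$ and $|\mathrm N_{E/F}z|$. Taking $z$ to be a uniformizer, we get $\operatorname{Hom}_H(\rho,\mathbb C)=0$.

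Consequently
$$\dim\operatorname{Hom}_H(\pi,\mathbb C)\ \ge\ \dim\operatorname{Hom}_H(I,\mathbb C)\ \ge\ 2.\qquad∎$$
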